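# The Fibonacci Unimodal Map of Higher Order.

Claude

*Autonomous unpublished manuscript*

## §1. Introduction.

Hofbauer and Keller [HK] singled out Fibonacci recurrence of the critical orbit as a likely source of pathological behavior for unimodal maps. For a non-degenerate critical point no pathology occurs. Lyubich and Milnor [LM] showed that the scaling ratios then tend to zero, and that there is an absolutely continuous invariant probability measure (an *acip*). They predicted [LM, §1, Remark 3] that the Fibonacci map $x^4+c$ behaves in the opposite way on both counts.

Keller and Nowicki [KN] proved the first half of this prediction: the geometry is bounded for every critical order $\ell>2$. They also showed that this does not imply the second half, since the acip persists for $\ell<2+\varepsilon$. At the other extreme, Bruin, Keller, Nowicki and van Strien [BKNS] found a wild attractor, and hence no acip, for very large $\ell$.

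Less has been known about moderate orders. Bruin and Todd [BT2] located the transitions exactly in a piecewise linear model. Dudko and Gaidashev [DG] showed by computer that a renormalization cycle of order $5.1$ has a wild attractor, while one of order $3.8$ does not. Zhang [Z], also by computer, showed that the complex Julia set of the quartic Fibonacci map has zero area. None of these results decides whether $x^4+c$ has an acip.

This paper proves the Lyubich–Milnor prediction and settles the question for every integer order.

Let $f(x)=|x|^\ell+c$ with $\ell\ge 2$, and let $x_i=f^i(0)$. Write $u(1)=1$, $u(2)=2$, $u(n+1)=u(n)+u(n-1)$. We call $f$ a *Fibonacci map of order $\ell$* if it has the kneading data of [LM, Lemma 2.1]:
$$\operatorname{sgn}x_{u(n)}=(-1)^{(n+1)(n+2)/2},\qquad \operatorname{sgn}x_j=\operatorname{sgn}x_{j-u(n)}\quad\text{for } u(n)<j<u(n+1).$$
Such a parameter $c$ exists for every $\ell$. The points with bounded orbit form an interval $I$. By [LM, Theorem 1.2], the closure $\overline{\mathcal O}$ of the critical orbit is a minimal Cantor set. It carries a single invariant probability measure $\nu$, which has zero entropy.

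> **Theorem 1.1.** *Let $f$ be a Fibonacci map of integer order $\ell\ge4$, for example the Fibonacci polynomial $x^4+c$. Then:*
>
> 1. *$f$ has no acip.*
> 2. *For Lebesgue almost every $x\in I$, the averages $\frac1n\sum_{j<n}\delta_{f^j(x)}$ converge weakly to the singular measure $\nu$.*

> **Theorem 1.2.** *A Fibonacci map of real order $2<\ell\le3$ has an acip.*

Together with the case $\ell=2$ from [LM], this gives the following.

> **Corollary 1.3.** *A Fibonacci map of integer order $\ell\ge 2$ has an acip if and only if $\ell\le3$. In particular, the quadratic one is the only Fibonacci polynomial $x^\ell+c$ with an acip.*

**Remark 1.** No approximation of the map or of its renormalizations is used. Every decimal below is the value of an explicit elementary expression and can be checked with a pocket calculator.

**Remark 2.** The results stop short of a full phase diagram. They do not cover non-integer orders above $3$, and they do not show that the transition between $3$ and $4$ occurs at a single value. Theorem 1.1 also does not say whether typical orbits converge to $\overline{\mathcal O}$ or only spend most of their time near it. Milnor's wild attractor problem for the full quartic family is not addressed.

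The proof is organized as follows. In §2 we construct a nest of intervals around the critical point. In §3 we induce a Markov map on it, and show that everything depends on whether the mean return time is finite. This construction is a variant of the random walk of [KN] and [BKNS]. The comparison of inward and outward flow is in the spirit of [AL], and the comparison of return times with scaling ratios appears, for large $\ell$, in [BT1].

Scaling ratios alone are too small to settle $\ell=4$. The additional ingredient is Lemma 3.2, which counts all orbits that loop through the closest preimages of the critical point. By symmetry and convexity, this count loses nothing to distortion.

In §4 we obtain explicit a priori bounds, and in §5 we prove Theorem 1.2. Theorem 1.1 is proved in §6 for even orders, using the known convergence of renormalization, and in §7 for odd orders. Standard facts on the Schwarzian derivative are collected in the Appendix.

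Throughout, $\gamma=(\sqrt5-1)/2=0.61803\ldots$, so that $u(n)\asymp\gamma^{-n}$. The letter $C$ denotes various positive constants independent of $n$.

## §2. Kneading.

Set
$$d_n=|x_{u(n)}|,\qquad G_n=\operatorname{sgn}(x_{u(n)})\,f^{u(n)},$$
and also $G_0=G_1=-f$ and $d_0=d_1$. Each $G_n$ is even, and $G_n(0)=d_n$.

We use three facts from [LM, §2]. The sequence $d_1,d_2,\dots$ decreases. The points $x_{u(n)}$ and $x_{u(n+2)}$ have opposite signs. The map $f^{u(n)}$ is monotone between $0$ and $x_{u(n+1)}$. It follows that
$$G_n=-G_{n-2}\circ G_{n-1}\qquad(n\ge2),\tag{2-1}$$
and that for $n\ge1$ the map $G_n$ decreases on $[0,d_{n+1}]$ from $d_n$ to $-d_{n+2}$. Let $z_n$ be its zero in this interval, and put
$$K_n=|G_n'(z_n)|.$$

> **Lemma 2.1.** *For $n\ge2$, the map $G_n$ is a decreasing diffeomorphism from $(0,z_{n-1})$ onto $(-d_{n-2},d_n)$, and*
> $$z_n<d_{n+1}<z_{n-1},\qquad G_n(z_{n+1})=z_{n-1}.$$
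> *For $n\ge4$ we have $G_n(x)=\varphi_n(x^\ell)$ on $[0,z_{n-1})$. Here $\varphi_n$ is a decreasing diffeomorphism with non-positive Schwarzian, from an open interval containing $[0,z_{n-1}^\ell)$ onto $(-d_{n-2},d_{n-4})$.*

**Proof.** By induction, $G_{n-1}$ carries $(0,z_{n-1})$ diffeomorphically onto $(0,d_{n-1})$, where $G_{n-2}$ has no critical point. The first assertion follows from (2-1).

The point $z_{n-1}$ is a turning point of $G_n$, with value $-d_{n-2}\ne-d_{n+2}$. Hence $d_{n+1}<z_{n-1}$. By (2-1), the point $G_n(z_{n+1})\in(0,d_n)$ is a zero of $G_{n-1}$, so it equals $z_{n-1}$.

Put $\varphi_n(t)=\operatorname{sgn}(x_{u(n)})f^{u(n)-1}(c+t)$, so that $\varphi_n=-G_{n-2}\circ\varphi_{n-1}$. The monotone branch of $\varphi_3$ through $0$ has image $(-d_1,\infty)$. Suppose the image of the branch of $\varphi_{n-1}$ contains $(0,z_{n-3})$. Then the branch of $\varphi_n$ has image $(-d_{n-2},d_{n-4})$, which contains $(0,z_{n-2})$. This completes the induction. $\square$

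Let $r_2=r_3$ be the positive fixed point of $G_1$, so that $-r_3$ is fixed by $f$.

> **Lemma 2.2.** *There are points $r_n$ and $l_n$, $n\geq 2$, with $l_2=r_3$, such that*
> $$G_n(r_{n+1})=-r_n,\qquad G_n(r_{n+2})=l_n,\qquad G_{n-1}(l_n)=r_{n+1},\tag{2-2}$$
> *and for $n\ge3$*
> $$d_{n+1}<r_{n+1}<l_n<z_{n-1}<d_n<r_n.\tag{2-3}$$

**Proof.** Since $G_1(z_2)=z_1$ and $G_1(z_1)=0$, we have $z_2<r_3<z_1$. Then $G_2(r_3)=-r_3<-d_4=G_2(d_3)$, so $r_3>d_3$.

Suppose $r_n\in(d_n,z_{n-2})$ for some $n\ge 3$. By Lemma 2.1 there is a unique $r_{n+1}\in(d_{n+1},z_{n-1})$ with $G_n(r_{n+1})=-r_n$. This defines all the $r_n$.

Define $l_n=G_n(r_{n+2})\in(0,d_n)$. Then (2-1) gives $G_{n-1}(l_n)=r_{n+1}$, and in particular $l_2=r_3$. For $n\ge3$, the decreasing map $G_{n-1}$ takes the values $l_{n-1},\ r_{n+1},\ 0$ at the points $r_{n+1},\ l_n,\ z_{n-1}$. By induction $l_{n-1}\ge r_n>r_{n+1}$, and (2-3) follows. $\square$

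Consider the intervals
$$T_n=(-r_n,r_n),\qquad A_n=(r_{n+1},r_n),\qquad B_n=(r_{n+1},l_n),$$
where $A_2=B_2=\emptyset$. For $n\ge3$, up to endpoints,
$$T_n=(-A_n)\cup T_{n+1}\cup A_n,$$
$$G_{n-1}(A_n)=(-A_{n-1})\cup T_n\cup B_{n-1},\qquad G_{n-1}(B_n)=A_n\cup B_{n-1}.\tag{2-4}$$

We also recall two standard facts.

* No subinterval of $I$ is mapped monotonically by all iterates of $f$. Indeed, there are no wandering intervals and all cycles are repelling [MS, Chapters II and IV]. In particular $r_n\to0$.
* The Cantor set $\overline{\mathcal O}$ has zero Lebesgue measure [Ma].

## §3. The induced Markov map.

A *piece* is an interval $W\subset T_3$, together with a time $m\ge0$, such that $f^m$ maps $W$ diffeomorphically onto $T_n$, $\pm A_n$ or $\pm B_n$. We call $T_n$, $A_n$ or $B_n$ its *type*, and $n$ its *level*. By (2-4), every piece splits into children as follows.

| type | types of the children | duration of the step |
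|---|---|---|
| $T_n$ | $A_n,\ T_{n+1},\ A_n$ | $0$ |
| $A_n$ | $B_{n-1},\ T_n,\ A_{n-1}$ | $u(n-1)$ |
| $B_n$ | $B_{n-1},\ A_n$ | $u(n-1)$ |

Start with the piece $T_3$ at time $0$ and split repeatedly, stopping whenever a new piece of type $T_3$ appears. The terminal pieces define a map $R$ whose branches are iterates of $f$ mapping diffeomorphically onto $T_3$.

Let $\tau(x)$ be the total duration of the steps taken by $x$. If $x$ never reaches a terminal piece, then either $\tau(x)=\infty$ or $x$ is a preimage of $0$. We ignore countable sets from now on.

Let $t_n,a_n,b_n$ be the sums of the lengths of all pieces of types $T_n,A_n,B_n$ in this tree. Then
$$E:=\int_{T_3}\tau\,dx=\sum_{n\ge3}(a_n+b_n)\,u(n-1).\tag{3-1}$$

For $n\ge 3$ put $\alpha_n=r_{n+1}/r_n$ and $\beta_n=r_{n+1}/l_n$. Define $\kappa_{n+1}\in(0,1)$ by
$$\left(\frac{1+\kappa_{n+1}}{1-\kappa_{n+1}}\right)^2=\frac{1+\alpha_n}{1-\alpha_n}\cdot\frac{1+\beta_n}{1-\beta_n}.\tag{3-2}$$

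> **Lemma 3.1.** *We have $a_3\le|T_3|$. For $n\ge4$, each of $t_n,\ a_n,\ b_{n-1}$ is at most*
> $$2r_n\prod_{k=4}^n(1-\kappa_k)^{-1}.$$

**Proof.** The pieces of type $A_3$ become terminal after one step, so they are disjoint.

By (A-1) in the Appendix, the middle child of a piece of type $T_n$ occupies a proportion at most $\alpha_n$ of it. For a piece of type $A_n$ with $n\ge 4$, the proportion is at most $\kappa_n$.

Let $i_n$ be the total length of the pieces of type $T_n$ whose parent has type $T_{n-1}$. These are the only steps from level $n-1$ to level $n$. Every point starts at level $3$, and each step changes its level by at most one. So a point passes from level $n$ to level $n-1$ no more often than it passes from $n-1$ to $n$. Integrating over $T_3$ gives
$$(1-\kappa_n)a_n\le i_n,\qquad b_{n-1}\le i_n.$$
Therefore
$$t_n\le i_n+\kappa_na_n\le\frac{i_n}{1-\kappa_n},\qquad i_{n+1}\le\alpha_nt_n.$$
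Since $i_4=2r_4$, the lemma follows by induction. $\square$

> **Lemma 3.2.** *We have $K_n>2$ for $n\ge3$. If $E<\infty$, then*
> $$z_n\le C\gamma^n\prod_{k=3}^n\left(1-\frac2{K_k}\right).\tag{3-3}$$

**Proof.** Each piece of type $T_n$ is the image of an inverse branch $\psi:T_n\to W$ of an iterate of $f$. For $n\ge4$ let $\sigma_n$ be the sum of $|\psi'(0)|$ over these pieces. Let $\sigma_3=1$, corresponding to the initial piece.

The function $|\psi'|$ is convex and $T_n$ is symmetric, so
$$|\psi'(y)|+|\psi'(-y)|\ge2|\psi'(0)|\qquad(y\in T_n).\tag{3-4}$$
In particular $t_n\ge2r_n\sigma_n$, so $\sigma_n$ is finite by Lemma 3.1.

Let $n\ge4$. Each non-terminal piece of type $T_{n-1}$ has a child of type $T_n$ with the same $\psi$. In addition, each piece of type $T_n$ has two grandchildren of type $T_n$, obtained through $A_n$ and $-A_n$. They contribute $|\psi'(\pm z_{n-1})|/K_{n-1}$ to $\sigma_n$. All these pieces are distinct, so (3-4) gives
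$$\sigma_n\ge\sigma_{n-1}+\frac{2}{K_{n-1}}\,\sigma_n.$$
Hence $K_{n-1}>2$, and
$$t_{n+1}\ge2r_{n+1}\sigma_{n+1}\ge2z_n\prod_{k=3}^n(1-2/K_k)^{-1}.$$

After each passage of a point through type $T_{n+1}$, its next step of positive duration lasts at least $u(n)$. Different passages lead to different such steps. Thus $E\ge t_{n+1}u(n)$, and (3-3) follows. $\square$

> **Lemma 3.3.** *If $E<\infty$, then $f$ has an acip. If $E=\infty$, then both conclusions of Theorem 1.1 hold.*

**Proof.** The points $\pm r_3$ map to a fixed point, so they do not belong to $\overline{\mathcal O}$. The finite endpoints of the image of a maximal monotone branch of $f^m$ lie on the critical orbit. Hence every branch of every iterate of $R$ extends diffeomorphically over a fixed neighborhood of $\overline{T_3}$. By the Koebe Principle, these branches have uniformly bounded distortion.

If $R$ is defined almost everywhere, it therefore has an ergodic invariant probability measure with density bounded above and below [MS, §V.2]. When $E<\infty$, spreading this measure along the orbit segments of length $\tau$ and normalizing gives an acip for $f$.

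Suppose now that $E=\infty$. All but countably many points of $I$ land in $T_3$, since $-r_3<f(x)<|x|$ for interior points of $I$ with $|x|>r_3$. So it suffices to consider $x\in T_3$.

Fix $N$, and let $\tau_N$ be the part of $\tau$ contributed by steps starting at levels at most $N$. It is integrable by Lemma 3.1. We claim that for almost every $x$, the times belonging to such steps have density zero. There are two cases.

* If $R$ is defined almost everywhere, the Birkhoff averages of $\tau_N$ under $R$ have a finite limit, while those of $\tau$ tend to infinity.
* Otherwise, bounded distortion shows that almost every point can be iterated by $R$ only finitely often. The total time spent in such steps is then finite.

During a step starting at level $n$, the orbit runs through the intervals $f^j(T_n)\ni x_j$, $0\le j<u(n-1)$. Their maximal length tends to zero as $n\to\infty$. To see this, note that for $j\ge1$ the map $f^{u(n-1)-j}$ carries $f^j(T_n)$ monotonically into $T_{n-1}$. An interval contained in $f^j(T_n)$ for infinitely many $n$, with $j$ depending on $n$, would therefore be mapped monotonically by all iterates of $f$.

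Letting $N\to\infty$, we find that for almost every $x$ each limit of $\frac1n\sum_{j<n}\delta_{f^j(x)}$ is supported on $\overline{\mathcal O}$. It is invariant, so it equals $\nu$. Integrating this convergence against an acip would show that the acip equals $\nu$. This is impossible, since $\overline{\mathcal O}$ has zero length. $\square$

## §4. A priori bounds.

We will use the ratios
$$\lambda_n=\frac{z_n}{z_{n-1}},\qquad s_n=\frac{d_{n+1}}{z_n},\qquad q_n=\frac{d_{n+2}}{d_n},\qquad p_n=\frac{d_n}{d_{n-4}}=q_{n-2}q_{n-4},$$
and we put $q=\limsup q_n$. From now on $n\ge5$.

> **Lemma 4.1.** *Let $0<x<x'<z_{n-1}$, $y=G_n(x)$ and $y'=G_n(x')$. Then*
> $$\frac{d_n-y}{d_n-y'}\cdot\frac{d_{n-2}+y'}{d_{n-2}+y}\ \le\ \left(\frac x{x'}\right)^\ell\ \le\ \frac{d_n-y}{d_n-y'}\cdot\frac{d_{n-4}-y'}{d_{n-4}-y}.\tag{4-1}$$

**Proof.** Let $(t_-,t_+)$ be the domain of $\varphi_n$, and put $t=x^\ell$ and $t'=(x')^\ell$. The cross-ratios
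$$\frac{t'}{t}\cdot\frac{t_+-t}{t_+-t'}\qquad\text{and}\qquad\frac t{t'}\cdot\frac{t'-t_-}{t-t_-}$$
do not decrease under $\varphi_n$. In each of them the second factor is at least one. Dropping it gives the two inequalities. $\square$

Write $M_L=\max_{0\le\rho\le1}\rho^L(1-\rho)=L^L/(L+1)^{L+1}$. This decreases with $L$.

> **Lemma 4.2.** *We always have $q\le\ell/(\ell+1)$. Moreover, $q<1/2$ if $\ell\le3$, $\;q<0.598$ if $\ell=5$, and $q<3/4$ if $\ell=7$.*

**Proof.** Put $\rho=d_{n+1}/d_n>q_n$. Apply the upper bound in (4-1) to $x=d_{n+2}$ and $x'=d_{n+1}$. Here $y>l_n>d_{n+1}$ by Lemma 2.2. For every $L\ge\ell$ we obtain
$$q_n^L\,\frac{1+q_n}{1+p_nq_n}\le\frac{\rho^L(1-\rho)}{1-p_n\rho}.\tag{4-2}$$

If $q_n\ge L/(L+1)$, then $\rho^L(1-\rho)\le q_n^L(1-q_n)$, and (4-2) forces $q_n\le p_n$. Thus
$$q_n\le\max\{L/(L+1),\ q_{n-2}q_{n-4}\}.$$
It follows first that $\sup q_n<1$, and then that $q\le L/(L+1)$.

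Now take the upper limit in (4-2), and use $(1-q^2\rho)^{-1}\le1+q^2\rho/(1-q^2)$. This gives
$$P_L(q):=\frac{q^L(1-q^2)}{1-q+q^2}\le(1-q^2)M_L+q^2M_{L+1}.\tag{4-3}$$
The function $P_L$ is log-concave, so on any interval its minimum is attained at an endpoint. The following table shows that (4-3) fails on the indicated intervals.

| $L$ | interval | $P_L$ at the endpoints exceeds | right side is below |
|---|---|---|---|
| 3 | $[1/2,\ 3/4]$ | $0.124,\ 0.22$ | $0.106$ |
| 5 | $[0.598,\ 5/6]$ | $0.0646,\ 0.14$ | $0.0633$ |
| 7 | $[3/4,\ 7/8]$ | $0.071,\ 0.10$ | $0.050$ |

$\square$

Apply the lower bound in (4-1) to the pair $z_n<d_{n+1}$, and the upper bound to the pair $z_{n+1}<z_n$. This gives
$$s_n^{-\ell}\ge\frac{1-q_nq_{n-2}}{1+q_n},\qquad \lambda_{n+1}^\ell\le\frac{s_{n-1}-1}{s_{n-1}-p_n}\le\frac{1-1/s_{n-1}}{1-p_n}.\tag{4-4}$$
With $\bar s=(1-q)^{-1/\ell}$, it follows that
$$\limsup s_n\le\bar s,\qquad \liminf\,(1-\lambda_n^\ell)\ge\frac{1-q^2}{\bar s-q^2}.\tag{4-5}$$

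The next observation reduces estimates for $2\le\ell\le3$ to the case $\ell=3$.

> **Lemma 4.3.** *Let $0<m<1$ and $k>0$, and suppose that $X=(1-m^{1/3})/k\le8/27$. Then $\big((1-m^{1/\ell})/k\big)^{1/\ell}\le X^{1/3}$ for $2\le\ell\le3$.*

**Proof.** Put $\theta=\ell/3$. Bernoulli's inequality gives $(1-m^{1/\ell})/k\le X/\theta$. By convexity, $(8/27)^{1-\theta}\le\theta$ on $[2/3,1]$. Hence $X/\theta\le X^\theta$. $\square$

> **Lemma 4.4.** *If $2\le\ell\le3$, then $q<0.126$ and $\limsup\lambda_n<0.355$. If $\ell=5$, then $q<0.485$.*

**Proof.** Define $\Lambda$ by $\Lambda^\ell=(1-1/\bar s)/(1-q^2)$. Then $\limsup\lambda_n\le\Lambda$ by (4-4).

In both cases Lemma 4.2 gives $\bar s\le1+1/\ell$. For $\ell=5$ this reads $1/0.402<1.2^5$. The function $(1-1/s)s^{-\ell}$ increases on $[1,1+1/\ell]$, so (4-4) also gives $\limsup\lambda_{n+1}/s_{n-1}\le\Lambda/\bar s$. Since
$$q_n=s_{n+1}\,\lambda_n\,\frac{\lambda_{n+1}}{s_{n-1}},$$
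we conclude that $q\le\Lambda^2$.

If $\ell\le3$, apply Lemma 4.3 with $m=1-q$ and $k=1-q^2$. Here $X<0.276$ because $q<1/2$. So, taking $L=3$ or $L=5$ according to the case,
$$q^{L/2}\le\Lambda^L\le\frac{1-(1-q)^{1/L}}{1-q^2}.\tag{4-6}$$
The outer inequality says that
$$Q_L(q):=q^{L/2-1}(1-q^2)\sum_{j=0}^{L-1}(1-q)^{j/L}\le1.$$
The function $Q_L$ is log-concave, and
$$Q_3(0.126)>1.002,\quad Q_3(0.5)>1.2,\quad Q_5(0.485)>1.007,\quad Q_5(0.598)>1.06.$$
This proves the bounds on $q$. For $L=3$, the right side of (4-6) is then less than $0.0447<0.355^3$. $\square$

## §5. Scaling and invariant measure up to order three.

In this section $2<\ell\le3$. By Lemma 4.4 and (4-4), for all large $n$,
$$q_n<0.126,\qquad p_n<0.016,\qquad\lambda_n<0.355,\qquad s_n^{-\ell}>0.874.\tag{5-1}$$

We first improve the bound on $\lambda_n$ on average. As in [LM, §5] and [KN], we use the chain rule at the critical value.

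> **Lemma 5.1.** $z_n\le C\,(0.339)^n$.

**Proof.** Let $D_n=|\varphi_n'(0)|$, so that $D_{n+2}=D_{n+1}|G_n'(d_{n+1})|$. Letting $x\to x'=d_{n+1}$ in the lower bound of (4-1) gives
$$|G_n'(d_{n+1})|\ge\ell\,\frac{d_n}{d_{n+1}}\cdot\frac{1+q_n}{1+q_{n-2}}\,(1-q_nq_{n-2}).$$
The two fractions telescope, so $D_n\ge C^{-1}(0.984\,\ell)^n/d_{n-1}$.

The same lower bound, with $x\to0$ and $x'=z_n$, gives $D_n\le2d_n/z_n^\ell$. Since $s_n$ is bounded,
$$z_n^\ell\le C\,(0.984\,\ell)^{-n}z_{n-1}z_{n-2}.$$

We have $0.984\,\ell\,(0.339)^{\ell-2}\ge1$ at $\ell=2$ and at $\ell=3$, and hence in between by log-concavity. So $\zeta_n=z_n/(0.339)^n$ satisfies $\zeta_n^\ell\le C\zeta_{n-1}\zeta_{n-2}$. As $\ell>2$, this sequence is bounded. $\square$

> **Lemma 5.2.** *For all large $n$ we have $\kappa_n<0.446$.*

**Proof.** Put $U_n=r_{n+2}/z_n<1$. The upper bound in (4-1), applied to $r_{n+2}<z_n$, gives
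$$U_n^\ell\le\frac{1-l_n/d_n}{0.984}.$$
Next apply the lower bound for $G_{n-1}$ to $l_n<z_{n-1}$. Since $r_{n+1}/d_{n-1}<0.355\,U_{n-1}$, we get
$$\left(\frac{l_n}{z_{n-1}}\right)^\ell\ge h(U_{n-1}),\qquad\text{where}\quad h(U)=\frac{1-0.355\,U}{1+0.045\,U}.$$
Together with (5-1), these give
$$U_n^\ell\le\frac{1-\big(0.874\,h(U_{n-1})\big)^{1/\ell}}{0.984}.\tag{5-2}$$

For $\ell=3$ the right side is below $0.19$. So by Lemma 4.3, inequality (5-2) remains true with $\ell$ replaced by $3$. Starting from $U_{n-1}\le1$, four applications give the successive bounds
$$0.58,\qquad0.5,\qquad0.483,\qquad0.48.$$
Thus $U_n\le0.48$ for large $n$.

We have $h(0.48)>0.812$ and $(0.874\,h(0.48))^{1/3}>0.892$. Since $\beta_n=U_{n-1}z_{n-1}/l_n$, inequality (5-2) and Lemma 4.3 give
$$\beta_n^3\le\frac{0.108}{0.984\cdot0.812}<0.514^3.$$

It remains to bound $\alpha_n=U_{n-1}z_{n-1}/r_n$. Put $v_n=r_n/d_n>1$. The upper bound in (4-1) for $G_{n-1}$, applied to $z_{n-1}<r_n$, gives
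$$\left(\frac{z_{n-1}}{r_n}\right)^\ell\le\frac{1+0.016\,v_{n-1}}{1+v_{n-1}}.$$
The right side is at most $0.508$. Hence $v_n^\ell\ge0.874/0.508$, and so $v_n>1.19$. Substituting this back gives $z_{n-1}/r_n<0.775$. Therefore $\alpha_n<0.372$.

The right side of (3-2) is now less than $6.81<(1.446/0.554)^2$. $\square$

**Proof of Theorem 1.2.** Recall that $r_n<z_{n-2}$. Lemmas 3.1, 5.1 and 5.2 give
$$a_n+b_n\le C\,(0.339/0.554)^n\le C\,(0.612)^n.$$
Since $0.612<\gamma$, the series (3-1) converges. Lemma 3.3 provides the acip. $\square$

## §6. Renormalization and even orders.

To use Lemma 3.2 we need an upper bound on $K_n$. For $1\le L\le\ell$, the map $t\mapsto G_n(t^{1/L})=\varphi_n(t^{\ell/L})$ has non-positive Schwarzian on $(0,z_{n-1}^L)$. This will let us treat all even orders with the single exponent $L=4$.

> **Lemma 6.1.** *For $1\le L\le\ell$,*
> $$|G_n'(z_{n+1})|=\frac{K_{n+1}}{K_{n-1}},\qquad \frac{K_nK_{n+1}}{K_{n-1}}\le\frac{L^2\,\lambda_{n+1}^{L-1}}{\lambda_n^2\,(1-\lambda_{n+1}^L)^2}.\tag{6-1}$$

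**Proof.** The equality is the chain rule for $G_{n+1}=-G_{n-1}\circ G_n$ at $z_{n+1}$. The map $G_n(t^{1/L})$ carries $[z_{n+1}^L,z_n^L]$ onto $[0,z_{n-1}]$. By (A-2),
$$\frac{|G_n'(z_{n+1})|}{Lz_{n+1}^{L-1}}\cdot\frac{K_n}{Lz_n^{L-1}}\le\left(\frac{z_{n-1}}{z_n^L-z_{n+1}^L}\right)^2,$$
which is the required inequality. $\square$

For the rest of this section $\ell\ge4$ is even. The generalized renormalizations of $f$ converge to a cycle of period two, whose two maps differ only by the sign of the non-central branch. The convergence is due to Nowicki and van Strien [NS, Theorem 7.1], and the description of the cycle to Buff [Bu]. See Smania [Sm, Theorem 2] for a stronger published statement. The claim about positive area in [NS], which has a known gap, plays no role here. We need only the following consequence.

> **Convergence Theorem** ([NS], [Bu], [Sm]). *The ratios $d_{n+1}/d_n$ tend to a limit $\lambda\in(0,1)$. The maps $G_n(d_nx)/d_n$ converge uniformly on a complex neighborhood of $[-\lambda,\lambda]$.*

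The limit map is analytic and decreases on $[0,\lambda]$ from $1$ to $-\lambda^2$. It thus has exactly one zero there, and this zero is interior. Consequently there are finite limits
$$\lambda_n\to\lambda,\qquad s_n\to s>1,\qquad K_n\to K\ge2.$$
Lemma 6.1 with $L=4$ now gives
$$|G_n'(z_{n+1})|\to1,\qquad K\le\frac{16\lambda}{(1-\lambda^4)^2}.\tag{6-2}$$

> **Lemma 6.2.** $\lambda>0.47$.

**Proof.** The map $H_n(t)=G_n(z_nt^{1/4})/z_n$ has non-positive Schwarzian. Consider the four values of $t$ corresponding to $0,\ z_{n+1},\ z_n,\ d_{n+1}$. In the limit, these points and their images are
$$0\mapsto s/\lambda,\qquad\lambda^4\mapsto1/\lambda,\qquad1\mapsto0,\qquad s^4\mapsto-s\lambda.$$
Expansion of their cross-ratio gives
$$\frac{(1-\lambda^4)\,s^4}{\lambda^4\,(s^4-1)}\le\frac{1+\lambda^2}{\lambda^2\,(s-1)},$$
that is,
$$\lambda^{-2}\le1+s^{-1}+s^{-2}+s^{-3}+s^{-4}.\tag{6-3}$$

Suppose that $\lambda\le0.47$. At the second and third points, $|H_n'|$ tends to $1/(4\lambda^3)$ and $K/4$ respectively. By (6-2),
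$$K\lambda^3\le\frac{16\lambda^4}{(1-\lambda^4)^2}<0.87,$$
so the first of these limits is the larger.

Now $|H_n'|^{1/2}$ is a concave function of the image coordinate $y$. For large $n$ it is larger at $y=1/\lambda_n$ than at $y=0$. So for $y<0$ it is at most its value at $0$. In other words, $|H_n'|\le K_n/4$ on $[1,s_n^4]$. Integrating and passing to the limit gives $s\lambda\le K(s^4-1)/4$. By (6-2),
$$\frac{s^4-1}{s}\ge\frac{(1-\lambda^4)^2}4>0.226.$$

The left side increases with $s$, and is less than $0.223$ at $s=1.054$. Hence $s>1.054$, and (6-3) gives $\lambda^{-2}<4.514$. This contradicts $\lambda^{-2}\ge0.47^{-2}>4.526$. $\square$

**Proof of Theorem 1.1 for even $\ell$.** Suppose that $E<\infty$. Taking $n$-th roots in (3-3) gives $\lambda\le\gamma(1-2/K)$. By (6-2),
$$F(\lambda):=\frac\lambda\gamma+\frac{(1-\lambda^4)^2}{8\lambda}\le1.$$
On $[0.47,1]$ we have
$$F'(\lambda)=\frac1\gamma-\frac{(1-\lambda^4)^2}{8\lambda^2}-\lambda^2(1-\lambda^4)>1.618-0.566-0.385>0.$$
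Also
$$F(0.47)>0.7604+0.2406>1.$$
This contradicts Lemma 6.2. So $E=\infty$, and Lemma 3.3 applies. $\square$

**Remark.** The argument applies unchanged to any real order $\ell\ge4$ for which the limits $\lambda\in(0,1)$, $s>1$ and $K$ exist and are finite.

## §7. Odd orders.

For odd $\ell\ge5$ we replace limits by geometric means.

> **Lemma 7.1.** *Let $\ell>3$, and suppose that $1-\lambda_n^\ell\ge\delta>0$ for all large $n$. If $E<\infty$, then*
> $$\delta^2\le\tfrac12\,\ell^2\gamma^{\ell-3}M_{\ell-3}.\tag{7-1}$$

**Proof.** Multiply the inequalities (6-1) with $L=\ell$. Since $K_n,K_{n+1}>2$ and $z_{n+1}<z_n$, we get
$$\prod_{k=3}^nK_k\le C\,(\ell/\delta)^{2n}\,z_n^{\ell-3}.$$
Pass to a subsequence along which $z_n^{1/n}\to\lambda$ and $\big(\prod_{k=3}^n2/K_k\big)^{1/n}\to w$. Both limits lie in $[0,1]$, and
$$2\delta^2/\ell^2\le w\,\lambda^{\ell-3}.$$

By the inequality of arithmetic and geometric means, the geometric means of the numbers $2/K_k$ and of the numbers $1-2/K_k$ have sum at most one. So (3-3) gives $\lambda\le\gamma(1-w)$. Hence
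$$2\delta^2/\ell^2\le\gamma^{\ell-3}w(1-w)^{\ell-3}\le\gamma^{\ell-3}M_{\ell-3}.\qquad\square$$

**Proof of Theorem 1.1 for odd $\ell$.** By (4-5), we may take any
$$\delta<\frac{1-q^2}{(1-q)^{-1/\ell}-q^2}.$$
This expression decreases with $q$. Lemmas 4.2 and 4.4 therefore give the following values.

| $\ell$ | $q$ is at most | admissible $\delta$ | $\delta^2$ exceeds | right side of (7-1) is below |
|---|---|---|---|---|
| 5 | $0.485$ | $0.843$ | $0.710$ | $0.708$ |
| 7 | $0.75$ | $0.66$ | $0.435$ | $0.293$ |
| 9 | $0.9$ | $0.39$ | $0.152$ | $0.128$ |

So (7-1) fails for these three orders.

For $\ell\ge9$ use $q\le\ell/(\ell+1)$. This allows any $\delta<1/(1+X_\ell)$, where
$$X_\ell=\big((\ell+1)^{1/\ell}-1\big)\,\frac{(\ell+1)^2}{2\ell+1}.$$
When $\ell$ increases by one, the first factor decreases, and the second is multiplied by at most $(\ell+2)/(\ell+1)\le1.1$. Thus $(1+X_\ell)^{-2}$ is multiplied by at least $1/1.21>0.82$. Meanwhile the right side of (7-1) is multiplied by at most $\gamma\,(10/9)^2<0.77$. So (7-1) fails for every integer $\ell\ge9$.

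Hence $E=\infty$ for all odd $\ell\ge5$, and Lemma 3.3 completes the proof. $\square$

## Appendix. Schwarz Lemma and Koebe Principle.

These facts can be found in [MS, §II.6 and §IV.1]. Let $g$ be a $C^3$ diffeomorphism between intervals with non-positive Schwarzian derivative,
$$Sg=\frac{g'''}{g'}-\frac32\left(\frac{g''}{g'}\right)^2\le0.$$
This class is closed under composition, and contains $t\mapsto t^p$ on $t>0$ for every $p\ge1$.

> **Schwarz Lemma.** *For $a<b<b'<a'$, the cross-ratio*
> $$\chi=\frac{(b'-b)(a'-a)}{(b-a)(a'-b')}$$
> *does not decrease under $g$. Hence neither do $1+\chi$ and $\chi/(1+\chi)$.*

If the middle interval has relative length $k=(b'-b)/(a'-a)$, then $\chi$ is smallest when that interval is centered. Therefore
$$\left(\frac{1+k}{1-k}\right)^2\le1+\chi\le\frac{(g(b')-g(a))\,(g(a')-g(b))}{(g(b)-g(a))\,(g(a')-g(b'))}.\tag{A-1}$$
Letting $b\to a$ and $b'\to a'$ in the Schwarz Lemma gives
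$$|g'(a)\,g'(a')|\le\left(\frac{g(a')-g(a)}{a'-a}\right)^2.\tag{A-2}$$

The condition $Sg\le0$ also says that $|g'\circ g^{-1}|^{1/2}$ is concave. In particular $|(g^{-1})'|$ is convex.

> **Koebe Principle.** *Let $W$ be a subinterval of the domain of $g$. Suppose the image of $g$ extends beyond $g(W)$ by at least $\varepsilon|g(W)|$ on each side. Then $|g'(x)/g'(x')|\le(1+1/\varepsilon)^2$ for all $x,x'\in W$.*
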